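\documentclass[notitlepage]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}

\title{The longest cycle in the barely supercritical hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q^d_p$ be the graph obtained by bond percolation on the $d$-dimensional hypercube, and let $p_c$ be the critical probability. We prove that, if $p=p_c(1+\eps)$ with $\eps\to0$ and $\eps^32^d\to\infty$, then with high probability the longest cycle of $Q^d_p$ has length
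\[
\Big(\frac34+\frac{\pi}{2\sqrt3}+o(1)\Big)\eps^2\,2^d .
\]
This determines the circumference asymptotically throughout the barely supercritical phase, starting at the edge of the critical window. Earlier work gave the order of magnitude, and only for constant $\eps$.
\end{abstract}

\section{Introduction}
The \emph{hypercube} $Q^d$ has vertex set $\{0,1\}^d$, two vertices being adjacent when their Hamming distance is one. In the \emph{percolated hypercube} $Q^d_p$, each edge is kept with probability $p$, independently of the others. We write $n=2^d$, and $L(G)$ for the \emph{circumference} of a graph $G$, the length of its longest cycle.

Ajtai, Koml\'os and Szemer\'edi~\cite{AKS82} and Bollob\'as, Kohayakawa and \L uczak~\cite{BKL92} showed that a giant component appears in $Q^d_p$ around $p=1/d$. Borgs, Chayes, van der Hofstad, Slade and Spencer~\cite{B1,B2} located the transition precisely. They defined the \emph{critical probability} $p_c$ as the value at which the component of a given vertex has expected size $\lambda n^{1/3}$, for a small constant $\lambda>0$, and proved critical behaviour in the window $p=p_c(1+O(n^{-1/3}))$. Above the window lies the \emph{barely supercritical phase}
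\begin{equation}\label{e:regime}
p=p_c(1+\eps),\qquad \eps=\eps(d)\to0,\qquad \eps^3n\to\infty .
\end{equation}
Van der Hofstad and Nachmias~\cite{HN} proved that in this phase \whp\footnote{With high probability, that is, with probability tending to $1$ as $d\to\infty$.} there is a unique giant component, of size $(2+o(1))\eps n$.

In the binomial random graph, long cycles are born together with the giant. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS81} found a cycle of linear length in $G(n,(1+\eps)/n)$ for every constant $\eps>0$, and \L uczak~\cite{L91} showed that the circumference has order $\eps^2n$ whenever $\eps\to0$ and $\eps^3n\to\infty$. His lower bound has leading constant $4/3$, and the upper bound of Kemkes and Wormald~\cite{KW} has leading constant about $1.74$.

It has long been expected that long cycles in $Q^d_p$ evolve in the same way (see~\cite{F14}). Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus~\cite{CEGKO} settled the threshold for Hamiltonicity. Anastos, Diskin, Erde, Kang, Krivelevich and Lichev~\cite{ADEKKL} found a nearly spanning cycle when $pd$ is a large constant, and conjectured that there is a cycle of linear length as soon as $pd=1+\eps$. Improving the bound $\Omega(n/(d\log d))$ of~\cite{DEKK}, Anastos~\cite{An} recently proved this conjecture, and showed that the circumference is $\Theta(\eps^2n)$ for every small \emph{constant} $\eps$. These results do not reach the phase~\eqref{e:regime}, where the long cycles first form and $\eps$ may be exponentially small in $d$. We determine the circumference in all of this phase, including the leading constant.

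\begin{theorem}\label{t:main}
Let $\alpha=\frac34+\frac{\pi}{2\sqrt3}=1.6568\ldots$ If $\eps=\eps(d)>0$ satisfies $\eps\to0$ and $\eps^32^d\to\infty$, then \whp
\[
L\big(Q^d_{p_c(1+\eps)}\big)=(\alpha+o(1))\,\eps^2\,2^d .
\]
\end{theorem}

Since $p_c=1/(d-1)+O(d^{-3})$, one may replace $p_c(1+\eps)$ by $(1+\eps)/(d-1)$ when $\eps\gg d^{-2}$. For smaller $\eps$ the usual vertex-by-vertex comparison with a branching process is too coarse. Short cycles are a second obstacle. There are about $n/(8d^2)$ four-cycles in $Q^d_p$, and for $\eps\ll1/d$ they cover far more vertices than the longest cycle does.

We deal with both problems by contracting the components of a slightly subcritical percolation. Blanc-Renaudie, Broutin and Nachmias~\cite{BBN} used such components, followed by sprinkling, to find the scaling limit inside the critical window. Here they reveal a weighted cubic tree, the local form of the structure found by Ding, Kim, Lubetzky and Peres~\cite{DKLP} in the young giant of $G(n,p)$. We solve an optimisation problem on this tree by the method of Aldous~\cite{Al}. As in~\cite{ADEKKL,An}, the cycle is then built by first finding disjoint paths and then merging them, but the merging must now preserve almost all of their length.

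The cubic structure suggests the following question about the next order.
\begin{question}
Under~\eqref{e:regime}, does $L(Q^d_p)$ have Gaussian fluctuations of order $\sqrt{\eps n}$?
\end{question}

Section~\ref{s:prel} collects tools from percolation. Sections~\ref{s:blocks} and~\ref{s:tree} study the contracted graph. The upper bound in Theorem~\ref{t:main} is proved in Section~\ref{s:upper}, and the lower bound in Sections~\ref{s:paths} and~\ref{s:merge}.

\subsection{Notation}
We identify $V(Q^d)$ with $\mathbb Z_2^d$. For nonnegative functions $f,g$ on this group, $f*g$ is their convolution, $\langle f,g\rangle=\sum_xf(x)g(x)$, $|f|=\sum_xf(x)$ and $f(v,S)=\sum_{w\in S}f(v-w)$. The uniform distribution on the neighbours of $0$ is denoted by $D$.

Retained edges are called \emph{open}. We write $\cC(x)$ for the component of $x$, $\cC=\cC(0)$, $\tau_p(x)=\P_p(x\in\cC)$ and $\chi(p)=|\tau_p|$. An \emph{arm} of length $r$ at $x$ is an open self-avoiding path of length $r$ starting at $x$, and $A_p(r)$ is the probability that there is one. A vertex is \emph{odd} in a subgraph if it has odd degree there. A subgraph is \emph{even} if it has no odd vertices.

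The letter $C$ stands for absolute constants. Asymptotics refer to $d\to\infty$, and implicit constants may depend on fixed parameters, except in Section~\ref{s:tree}, where they are absolute. We write $o_\delta(1)$ for a quantity bounded by a function of $\delta$ that tends to $0$ as $\delta\to0$. Logarithms are natural, and immaterial rounding is omitted.

\subsection{Proof outline}
Fix a small $\delta>0$. We first percolate at $p_c(1-\eps/\delta)$, call the components \emph{blocks}, and then sprinkle up to $p$. The mean block size is $\chi\approx\delta/\eps$. The blocks that matter have about $\chi^2$ vertices, and their number is of order $N=n/\chi^3$.
\begin{enumerate}
\item The sprinkled edges between these blocks form a graph $\Gamma$ which converges locally to a barely supercritical branching tree. Moreover, the length of every long open cycle is close to $\chi$ times its number of sprinkled edges (Section~\ref{s:blocks}).
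\item The largest subgraph of $\Gamma$ with very few odd vertices has about $\alpha\delta^2N$ edges. The constant comes from an explicit solution of a recursion on the cubic tree with exponential weights (Section~\ref{s:tree}).
\item A long cycle projects to such a subgraph, which gives the upper bound $\alpha\delta^2N\chi\approx\alpha\eps^2n$ (Section~\ref{s:upper}).
\item Conversely, such a subgraph lifts to disjoint open paths (Section~\ref{s:paths}).
\item A little more sprinkling merges the paths (Section~\ref{s:merge}). If $\eps\le d^{-3}$, then the blocks behave like random sets and single edges suffice. If $\eps>d^{-3}$, then we first build exponentially long chains, and join these using concentration of measure.
\end{enumerate}

\section{Preliminaries}\label{s:prel}
We use the following known results.
\begin{thm}\label{t:known}
For a sufficiently small fixed $\lambda$ and large $d$, the following hold.
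\begin{enumerate}
\item[(a)] \cite{HS} $p_c=1/(d-1)+O(d^{-3})$.
\item[(b)] \cite[Theorems 1.2 and 1.5]{B1} For $s\in(0,1]$ we have $\chi(p_c(1-s))\le2/s$. If $s^3n\to\infty$, then $\chi(p_c(1-s))=(1+o(1))/s$.
\item[(c)] \cite{B2} For $p\le p_c$ and all $x$, $\tau_p^{*3}(x)\le\one_{x=0}+C(1/d+\chi(p)^3/n)$.
\item[(d)] \cite[Theorem 1.3]{B1} $\P_{p_c}(|\cC|\ge k)\le C/\sqrt k$ for all $k\ge 1$.
\item[(e)] \cite[Section 7]{HN} There is $m=\Theta(d\log d)$ such that the average of the distributions of the non-backtracking random walk at times $m$ and $m+1$ is at most $(1+o(1))/n$ at every vertex.
\end{enumerate}
\end{thm}
Part (d) is stated in~\cite{B1} for $k$ up to order $n^{2/3}$, and for larger $k$ it is Markov's inequality.

The BK inequality~\cite{BK} bounds the probability that increasing events occur on disjoint sets of edges by the product of their probabilities. With several rounds of percolation, we apply it to parallel copies of the edge set. It yields the tree-graph inequalities~\cite{AN}
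\begin{equation}\label{e:tg}
\P_p(y,z\in\cC(x))\le\sum_w\tau_p(x-w)\tau_p(w-y)\tau_p(w-z),\qquad \E_p|\cC|^k\le(2k-3)!!\,\chi(p)^{2k-1}.
\end{equation}

We often use \emph{thinning}. For $p'\le p$, we obtain $Q^d_{p'}$ by deleting edges of $Q^d_p$ independently, and a given open subgraph with $\ell$ edges survives with probability $(p'/p)^\ell$.

If components are revealed one after another and $S$ is the union of those revealed so far, then the next one is the component of some vertex $v$ in a fresh percolation on $Q^d-S$. We take it to be empty if $v\in S$. It is therefore contained in the component $\widehat\cC$ of $v$ in a fresh percolation on all of $Q^d$, which we call its \emph{free copy}. By the BK inequality,
\begin{equation}\label{e:loss}
\P(y\text{ lies in }\widehat\cC\text{ but not in the new component})\le\sum_{w\in S}\tau_p(v-w)\tau_p(w-y).
\end{equation}
In particular, the expected number of vertices lost is at most $\chi(p)\tau_p(v,S)$.

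\begin{lemma}\label{l:second}
Let $p=p_c(1-\eta)$ with $\eta\to0$ and $\eta^3n\to\infty$, and write $\tau=\tau_p$, $\chi=\chi(p)$. Then $\|D*\tau^{*3}\|_\infty=o(1)$, $\|\tau^{*3}\|_\infty\le2$ and $\E|\cC|^2=(1+o(1))\chi^3$.
\end{lemma}
\begin{proof}
The first two claims follow from Theorem~\ref{t:known}(b),(c), and $\E|\cC|^2\le\chi^3$ by~\eqref{e:tg}. Given three vertices, there is at most one $w$ such that they lie in three different components of $\cC(w)-w$. By transitivity, $\E|\cC|^2$ is thus at least the expected sum of $|K||K'||K''|$ over ordered triples of distinct components of $\cC-0$.

Reveal these components by going through the neighbours $e_1,\dots,e_d$ of $0$. If $0e_i$ is open, let $K_i$ be the component of $e_i$ off $\{0\}\cup K_1\cup\dots\cup K_{i-1}$, and let $\widehat K_i$ be its free copy. Otherwise let both be empty. The $\widehat K_i$ are independent with mean size $p\chi$, so the sum of $\E|\widehat K_i||\widehat K_j||\widehat K_k|$ over distinct $i,j,k$ is $(1-o(1))\chi^3$. By~\eqref{e:loss} and~\eqref{e:tg},
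\[
\E\big[|\widehat K_i||\widehat K_j||\widehat K_k\setminus K_k|\big]\le(p\chi)^3\Big(\tau(e_k)+p\sum_l\tau^{*2}(e_k-e_l)+\tau^{*3}(e_k-e_i)+\tau^{*3}(e_k-e_j)\Big).
\]
The bracket has average $o(1)$ over $k$. Hence replacing the free copies by the $K_i$ costs $o(\chi^3)$.
\end{proof}

Kozma and Nachmias~\cite{KN} proved the analogue of the next bound for the intrinsic radius. We need it for arbitrary self-avoiding paths, and use the relative entropy method of~\cite{DM,Hu}.

\begin{lemma}\label{l:arm}
For all $r\ge1$ we have $A_{p_c}(r)\le C/r$. Hence $A_p(r)\le C\max\{1,p/p_c\}^r/r$ for all $p$.
\end{lemma}
\begin{proof}
Let $r\ge64$ be a power of two and $p'=p_c(1-32/r)$. On an arm of length $r$ at $0$, each of the first $r/2$ vertices is connected to $0$ and has a disjoint arm of length $r/2$. Thus
\[
A_{p'}(r)\le(2/r)\chi(p')A_{p_c}(r/2)\le A_{p_c}(r/2)/8.
\]
Let $\mathcal E$ be the event that $0$ has an arm of length $r$ and $|\cC|<r^2$. It is decided by exploring $\cC$ until $r^2$ vertices are found. At $p_c$ this makes at most $d\,\E\min\{|\cC|,r^2\}\le Cdr$ queries on average. Each query contributes at most $(p_c-p')^2/(p'(1-p'))\le C/(dr^2)$ to the relative entropy of the exploration at $p_c$ with respect to that at $p'$. Relative entropy bounds the squared Hellinger distance, so $\P_{p_c}(\mathcal E)\le2\P_{p'}(\mathcal E)+C/r$. With Theorem~\ref{t:known}(d) we get $A_{p_c}(r)\le A_{p_c}(r/2)/4+C/r$, and the first claim follows by induction. The second follows by thinning.
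\end{proof}

Let $g_t(x)$ be the probability at $p_c$ that $0$ and $x$ are joined by an open path of length at most $t$. The second estimate in (a) below is a form of the uniform connection bound of~\cite{HN}.

\begin{lemma}\label{l:kernel}
(a) For $t\ge6$ we have $g_t\le3\tau_{p_c(1-1/t)}$, and so $|g_t|\le6t$. For $p\le p_c$ we have $\tau_p\le g_m+(1+o(1))\chi(p)/n$.

(b) For every vertex set $X$ and $t\ge1$, $\langle\one_X,D^{*t}*\one_X\rangle\le|X|\big(0.9^t+2|X|\e^{-0.405d}\big)$.
\end{lemma}
\begin{proof}
(a) The first claim follows by thinning. For the second, split a path of length more than $m$ after $m$ or $m+1$ steps, apply the BK inequality, and average the two bounds. Then use Theorem~\ref{t:known}(e) and $(p_c(d-1))^{m+1}=1+o(1)$.

(b) The eigenvalues of convolution with $D$ are $1-2i/d$, with multiplicities $\binom di$. By Hoeffding's inequality, at most $2n\e^{-0.405d}$ of them exceed $0.9$ in absolute value. The squared coefficient of $\one_X$ on each normalised character is at most $|X|^2/n$.
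\end{proof}

Finally, we recall a standard consequence of depth-first search.
\begin{lemma}[see~\cite{BKS}]\label{l:dfs}
Suppose that a digraph on $k$ vertices has an arc from $I$ to $J$ for all disjoint sets $I,J$ of at least $\delta k$ vertices, where $\delta>0$ is small and $k$ is large. Then it has a directed cycle on at least $(1-5\delta)k$ vertices.
\end{lemma}

\section{Contracting the subcritical components}\label{s:blocks}
From now on $\eps$ satisfies~\eqref{e:regime} and $\delta>0$ is a small constant. Set
\[
\eta=\eps/\delta,\qquad p_0=p_c(1-\eta),\qquad\tau=\tau_{p_0},\qquad\chi=\chi(p_0)=(1+o(1))/\eta,\qquad N=n/\chi^3 .
\]
Then $N\to\infty$ and $\delta^2N\chi=(1+o(1))\eps^2n$. Let $\omega_0$ and $\omega_1$ be independent percolations with parameters $p_0$ and $q$, where $qd\chi$ tends to a constant $b>0$. The components of $\omega_0$ are the \emph{blocks}, and the edges of $\omega_1\setminus\omega_0$ are \emph{sprinkled}. The main case is $q=q_1$, defined by $(1-p_0)(1-q_1)=1-p_c(1+\eps)$. Then $\omega_0\cup\omega_1$ is distributed as $Q^d_{p_c(1+\eps)}$, and $b=1+\delta$.

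Let $B_0$ be the block of $0$, and let $\mu_d$ be the size-biased law of $|B_0|/\chi^2$. By Theorem~\ref{t:known}(d), Lemma~\ref{l:second} and~\eqref{e:tg}, $\mu_d([0,x])\le C\sqrt x$, the mean of $\mu_d$ tends to $1$, and its second moment is at most $3$. It suffices to prove our estimates along a subsequence of any given subsequence, so we may assume that $\mu_d$ converges weakly to some $\mu$. Fix $a\in[\delta^{40}/2,\delta^{40}]$ such that $a$ and $1/a$ are not atoms of $\mu$.

The \emph{type} of a block $B$ is $|B|/\chi^2$, and $B$ is \emph{nice} if its type lies in $[a,1/a]$. We have
\begin{equation}\label{e:nice}
\E\big[|B_0|;\,B_0\text{ is not nice}\big]\le C\sqrt a\,\chi,\qquad\P(|B_0|\ge a\chi^2)\le1/(a\chi).
\end{equation}
Let $\nu(dx)$ be the restriction of $\mu(dx)/x$ to $[a,1/a]$, and let $|\nu|\le1/a$ be its mass. On this interval, $\chi$ times the law of the type of $B_0$ converges to $\nu$, and
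\begin{equation}\label{e:mom}
\Big|\int x\,d\nu-1\Big|\le C\sqrt a,\qquad\Big|\int x^2\,d\nu-1\Big|\le C\sqrt a,\qquad\int x^3\,d\nu\le3 .
\end{equation}

Let $\Gamma$ be the multigraph on the nice blocks whose edges are the sprinkled edges joining two distinct nice blocks. Let $\cT$ be the random tree whose root has type distributed proportionally to $\nu(dx)/x$, and in which the types of the children of a vertex of type $x$ form a Poisson process of intensity $bx\,\nu(dy)$.

\begin{proposition}\label{p:local}
The graph $\Gamma$, with its types, converges locally in probability to $\cT$. Moreover $|V(\Gamma)|/N\to\int x^{-1}d\nu$ and $|E(\Gamma)|/N\to b|\nu|^2/2$ in probability.
\end{proposition}

In particular the degrees are uniformly integrable, so a sufficiently small proportion of the vertices meets only a small proportion of the edges. We begin with some first-moment estimates. Put $M=\sqrt{\log(1/\eps)}$.

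\begin{lemma}\label{l:counts}
In expectation: (a) for fixed $j\ge2$, $\Gamma$ has $o(N)$ cycles of length $j$; (b) the sum of the squared degrees of $\Gamma$ is $O(N)$; (c) there are $o(N)$ nice blocks of $\omega_0$-diameter more than $M\chi$.
\end{lemma}
\begin{proof}
Connections inside different blocks occur disjointly, so the BK inequality applies to them.

(a) Weight each cycle by $|B|/(a\chi^2)\ge1$ for one of its blocks $B$. By~\eqref{e:tg} and Lemma~\ref{l:second}, the expectation is at most
\[
\frac n{a\chi}\,\big(\tau*(qd\,D*\tau)^{*j}\big)(0)=O\Big(\frac{n(qd)^2}{\chi}\|D*\tau^{*3}\|_\infty\Big)=o(N).
\]

(b) By~\eqref{e:nice}, the expected number of edges is at most $nqd(a\chi)^{-2}=O(N)$, and that of paths with two edges is at most $n\chi(qd)^2(a\chi)^{-2}=O(N)$. Parallel edges are covered by (a).

(c) Every vertex of such a block has an arm of length $M\chi/2$ in $\omega_0$. By Lemma~\ref{l:arm}, the expectation is at most $Cn/(M\chi\cdot a\chi^2)=o(N)$.
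\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
Fix $R$ and a vertex $x$. Reveal the block of $x$ and, if it is nice, explore $\Gamma$ from it by breadth-first search to depth $R$. Let $S$ denote the union of the blocks revealed so far. To process a nice block $B$, run one \emph{trial} for each of the $d|B|$ pairs $(u,v)$ with $u\in B$ and $v$ adjacent to $u$. If $v\notin S$, the trial succeeds when $uv\in\omega_1$. If $v\in S$, let it succeed with probability $q$ using auxiliary randomness. After a success, reveal the new block at $v$, which is empty if $v\in S$, together with its free copy. The nice blocks so found are the children of $B$.

If $B$ has type $y$, then the types in $[a,1/a]$ of the free copies produced at $B$ converge to a Poisson process of intensity $by\,\nu$. We show that the true blocks have almost the same sizes. Let $S_x$ be the final set $S$. By~\eqref{e:loss}, the expected total number of vertices lost from the free copies is at most
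\[
qd\chi\;\E\langle\one_{S_x},D*\tau*\one_{S_x}\rangle .
\]
Every vertex of $S_x$ is joined to $x$ by an open path with at most $R$ sprinkled edges. Put $\kappa=\sum_{j\le R}\tau*(qd\,D*\tau)^{*j}$, so that $|\kappa|=O(\chi)$ and $\P(y\in S_x)\le\kappa(x-y)$. Splitting two such paths at a branch vertex gives $\P(y,z\in S_x)\le\sum_w\kappa(x-w)\kappa(w-y)\kappa(w-z)$. Hence the expected loss is
\[
O\big(|\kappa|\,(\kappa*\kappa*D*\tau)(0)\big)=o(\chi).
\]
The block of $x$ is nice with probability of order $1/\chi$. Conditionally on this, the loss is therefore $o(\chi^2)$ in probability. As $a$ and $1/a$ are not atoms, the search tree converges in law to the first $R$ generations of $\cT$, except that the root type has law proportional to $\nu$.

Let $f$ be a bounded continuous function of the search tree, and let $Z$ be its sum over all nice root blocks. Dividing by the size of the root block, we get $\E Z=(\E f(\cT)\int x^{-1}d\nu+o(1))N$.

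To compute $\E Z^2$, run a second search from an independent uniform vertex $x'$, with $S$ initially equal to $S_x$. Given the first search, the presence of $S_x$ adds $O(\chi^2|S_x|/n)$ to the expected loss. The probability that $x'\in S_x$, or that a sprinkled edge joins a newly revealed block to $S_x$, is $O(|S_x|/n)$. Outside this event the second search finds the true search tree of $x'$. Now $\E|S_x|=O(\chi)$, and both roots are nice with probability of order $\chi^{-2}$. Conditionally on that, the extra loss has mean $O(\chi^2/N)$ and the exceptional event has probability $O(1/N)$. So the two trees are asymptotically independent, $\E Z^2=(\E Z)^2+o(N^2)$, and $Z/N$ converges in probability.

In particular the sizes of balls in $\Gamma$ are tight. By Lemma~\ref{l:counts}(a), \whp\ only $o(N)$ balls of radius $R$ contain a cycle, and the other balls equal their search trees. The number of edges converges by Lemma~\ref{l:counts}(b).
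\end{proof}

The next lemma lets us measure length by counting sprinkled edges.

\begin{lemma}\label{l:length}
Suppose that $b\le1+2\delta$. Then \whp\ every cycle of $\omega_0\cup\omega_1$ with $\ell$ edges, $j$ of them sprinkled, satisfies $|\ell/\chi-j|\le6\sqrt\delta\,j+\sqrt N$.
\end{lemma}
\begin{proof}
Put $s=\sqrt\delta$, $z=s/\chi$ and $\bar b=qd\chi$. Consider an oriented cycle with $j$ sprinkled edges and at least $h$ other edges. Choose $i\ge3$ of the other edges and mark their terminal vertices. This gives a sequence of $i$ marks and $j$ sprinkled edges, joined cyclically by disjoint paths of $\omega_0$, and different choices give different sequences. By the BK inequality and Lemma~\ref{l:second}, the expected number of such sequences is at most
\[
\binom{i+j}i\,n\,\|\tau^{*3}\|_\infty\,\chi^{i+j-3}(qd)^j\le2N\binom{i+j}i\chi^i\,\bar b^j .
\]
Multiply by $z^i$ and sum over $i\ge3$. If $zh\to\infty$, then $\sum_{i\ge3}\binom hiz^i\ge(1+z)^h/2$, so the cycle exists with probability at most $4N\bar b^j(1-s)^{-j-1}(1+z)^{-h}$. For $h=((1+5s)j+\sqrt N)\chi$ this is at most $8N\exp(-\delta j-s\sqrt N/2)$, and the sum over $j\ge0$ tends to $0$.

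Now let $j\ge\sqrt N$, and suppose that the cycle has at most $h=(1-5s)j\chi$ other edges. Thin $\omega_0$ by the factor $1-z$. The cycle survives with probability at least $(1-z)^h$, and $\chi$ becomes $(1+o(1))\chi/(1+s)$ by Theorem~\ref{t:known}(b). The count above with $i=0$ bounds the probability of such a cycle by
\[
CN\Big(\frac{b+o(1)}{1+s}\Big)^j(1-z)^{-h}\le CN\e^{-\delta j}.
\]
The sum over $j\ge\sqrt N$ tends to $0$. Since $\chi\to\infty$, the lemma follows.
\end{proof}

\section{Optimising over even subgraphs}\label{s:tree}
In this section $b=1+\delta$. For the lower bound we shall \emph{reserve} each nice block independently with probability $a$. Deleting the reserved blocks from $\Gamma$ replaces $\nu$ by $(1-a)\nu$ in Proposition~\ref{p:local} and preserves~\eqref{e:mom}. So the following result holds both before and after this deletion.

\begin{proposition}\label{p:even}
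(a) \textbf{Whp} every subgraph of $\Gamma$ with at most $a^{0.4}N$ odd vertices has at most $(\alpha+o_\delta(1))\delta^2N$ edges.

(b) For every fixed $\rho>0$, \whp\ $\Gamma$ has a subgraph $F$ with at least $(\alpha-o_\delta(1))\delta^2N$ edges and at most $\rho N$ odd vertices, in which at most $C\delta^4N$ edges meet a vertex of $F$-degree at least four.
\end{proposition}

As a local limit of finite graphs, $\cT$ is unimodular; see~\cite{AL} for this notion and the mass transport principle. A random subgraph is \emph{invariant} if it is jointly unimodular with $\cT$. We normalise \emph{densities} of invariant sets of vertices and edges so that they correspond to counts in $\Gamma$ divided by $N$.

\subsection{The core and the kernel}
Directed edges of $\cT$ with types $(x,y)$ have density $b\,\nu(dx)\nu(dy)$, and the trees on their two sides are independent. Put
\[
\psi(t)=b\int(1-\e^{-ty})\,\nu(dy),\qquad\theta_0=b|\nu|,\qquad\theta_{j+1}=\psi(\theta_j).
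\]
A vertex of type $y$ has a Poisson$(\theta_jy)$ number of children whose subtrees have height at least $j$. The edges with height at least $j$ on both sides have density $\theta_j^2/(2b)$. By~\eqref{e:mom} and concavity, $\theta_j$ decreases to the positive fixed point $\theta=2\delta+O(\delta^2)$ of $\psi$.

The \emph{core} consists of the edges with both sides infinite. It has density $\theta^2/(2b)=2\delta^2+O(\delta^3)$. Seen from a typical core edge, it consists of two independent Galton--Watson trees with offspring distribution
\[
\pi_k=\frac b\theta\int\frac{(\theta y)^k}{k!}\e^{-\theta y}\,\nu(dy),\qquad k\ge1 .
\]
By~\eqref{e:mom}, $\pi_2=\delta+O(\delta^2)$ and $\sum_{k\ge3}\pi_k=O(\delta^2)$, so $\psi'(\theta)=\pi_1=1-\delta+O(\delta^2)$. Let $R=\lceil a^{-1/4}\rceil$. Concavity of $\psi$ gives
\begin{equation}\label{e:thetaR}
0\le\theta_R-\theta\le\theta_0\pi_1^R\le a .
\end{equation}

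Suppressing the vertices of degree two in the core gives the \emph{kernel}. Its edges have density $2\delta^3+O(\delta^4)$, and a given end of a typical kernel edge has degree three with probability $1-O(\delta)$. The kernel edges have independent geometric lengths, independent of the shape of the kernel. We write these lengths as $\lceil W_e/\log(1/\pi_1)\rceil$, with independent standard exponential variables $W_e$.

For an invariant set $F$ of kernel edges, let $W(F)=\E[W_e;\,e\in F]$, where $e$ is a typical kernel edge. The corresponding subgraph of $\cT$ has density
\begin{equation}\label{e:density}
(2W(F)+O(\delta))\,\delta^2 .
\end{equation}
By the Cauchy--Schwarz inequality, changing a proportion $\xi$ of the kernel edges changes $W(F)$ by at most $\sqrt{2\xi}$.

\subsection{Solving the problem on the kernel}
Define $\phi(x_1,x_2)=\max\{x_1,x_2\}-\max\{0,x_1+x_2\}$. Its absolute value is $\min\{|x_1|,|x_2|\}$, and its sign is opposite to that of $x_1x_2$.

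\begin{lemma}\label{l:rde}
Let $X,X'$ be independent with
\[
\P(X>x)=u(x)=\frac{3\e^x}{1+3\e^{2x}},\qquad\P(X<-x)=v(x)=\frac1{1+3\e^{2x}}\qquad(x\ge0).
\]
Let $Y=\phi(X,X')$, and let $W$ be an independent standard exponential variable. Then $W+Y$ has the law of $X$. If $Y'$ is an independent copy of $Y$, then $\E[W;\,W+Y+Y'>0]=\alpha/2$.
\end{lemma}
\begin{proof}
We have $u(0)+v(0)=1$, $u^2=3v(1-v)$, and
\[
u'=2uv-u,\qquad v'=v-u^2-v^2 .
\]
Also $\P(Y>x)=2uv$ and $\P(Y<-x)=u^2+v^2$ for $x\ge0$. The displayed equations say that $G(x)=\P(X>x)$ solves $G'(x)=\P(Y>x)-G(x)$ on the real line. The unique bounded solution is $\P(W+Y>x)$, which proves the first claim.

The size-biased law of $W$ is that of a sum of two independent copies of $W$. So the expectation equals
\[
\P(X+X'>0)=\frac9{16}+2\int_0^{1/4}\sqrt{3v(1-v)}\,dv=\frac9{16}+\frac{\pi}{4\sqrt3}-\frac3{16}=\frac\alpha2.\qedhere
\]
\end{proof}

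\begin{lemma}\label{l:opt}
(a) If $F$ is an invariant set of kernel edges whose odd vertices have density $O(\delta^4)$, then $W(F)\le\alpha/2+o_\delta(1)$.

(b) There is an invariant even set $F^*$ of kernel edges with $W(F^*)\ge\alpha/2-o_\delta(1)$.
\end{lemma}
\begin{proof}
Following~\cite{Al}, we attach messages $Y_{u\to v}$ and $X_{u\to v}=W_{uv}+Y_{u\to v}$ to the directed kernel edges. If $u$ has degree three and its other neighbours are $w,w'$, we require $Y_{u\to v}=\phi(X_{w\to u},X_{w'\to u})$. If $u$ has larger degree, then $Y_{u\to v}$ is a fresh copy of $Y$. On a finite subtree, such messages are obtained by feeding in independent copies of $Y$ at the boundary. These laws are consistent by Lemma~\ref{l:rde}, so they define an invariant process. For each edge $e=uv$, the variables $W_e$, $Y_{u\to v}$ and $Y_{v\to u}$ are independent, and the last two have the law of $Y$.

Put $s_e=W_e+Y_{u\to v}+Y_{v\to u}$ and $F_0=\{e:s_e>0\}$. Then $W(F_0)=\alpha/2$. Let $v$ have degree three, and for an even-sized set $A$ of edges at $v$ let $X(A)=\sum_{uv\in A}X_{u\to v}$. By the definition of $\phi$,
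\begin{equation}\label{e:se}
s_e=\max_{A\ni e}X(A)-\max_{A\not\ni e}X(A)\qquad\text{for each edge $e$ at $v$}.
\end{equation}
Ties have probability zero, so the edges of $F_0$ at $v$ form the maximiser $A_0$ of $X(A)$. In particular, $v$ is not odd in $F_0$.

(a) Take $F$ and the messages to be conditionally independent given the weighted kernel. For $e=uv$ put $c_{v,e}=X_{u\to v}-s_e/2$, so that $c_{u,e}+c_{v,e}=W_e$. At a vertex $v$ of degree three, an even-sized set $A\ne A_0$ differs from $A_0$ in exactly two edges $e,e'$. By~\eqref{e:se}, both $|s_e|$ and $|s_{e'}|$ are at most $X(A_0)-X(A)$. Hence
\[
\sum_{f\in A_0}c_{v,f}-\sum_{f\in A}c_{v,f}=X(A_0)-X(A)-\frac{|s_e|+|s_{e'}|}2\ge0 .
\]
Summing over vertices by mass transport, we get, for a typical incident pair $(v,e)$,
\[
W(F)-W(F_0)\le2\,\E\big[|c_{v,e}|;\ v\text{ is odd in $F$ or has degree at least four}\big].
\]
The event has probability $O(\delta)$ and $c_{v,e}$ has bounded second moment, so this is $O(\sqrt\delta)$.

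(b) There are $O(\delta)$ odd vertices of $F_0$ per kernel edge, and we repair them in stages $t=1,2,\ldots$ At stage $t$, use independent labels to choose an invariant maximal matching of the current odd vertices into pairs at kernel distance at most $2t$. Add the paths between matched vertices modulo two. Afterwards the balls of radius $t$ around the odd vertices are disjoint and each has at least $2^t$ vertices, so there are at most $2^{-t}$ odd vertices per kernel edge. The expected total number of changes to a typical kernel edge is at most $\sum_tt\min\{C\delta,2^{1-t}\}=o_\delta(1)$. So the process converges almost surely to an even set $F^*$ with the required weight.
\end{proof}

\subsection{Returning to the finite graph}
To \emph{prune} a subgraph is to delete all its pendant edges, $R$ times in succession. A round deletes at most as many edges as there are odd vertices, and does not increase the number of odd vertices. In a tree, each surviving edge has height at least $R$ on both sides. The argument for part (b) below is an analogue of the augmenting path argument for matchings (see~\cite{EL}).

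\begin{proof}[Proof of Proposition~\ref{p:even}]
By Proposition~\ref{p:local}, it is enough to treat a deterministic sequence of graphs $\Gamma$ with the limits stated there. Given subgraphs $F\subseteq\Gamma$, the pairs $(\Gamma,F)$ converge along a subsequence to $\cT$ with an invariant subgraph, which we also call $F$. By uniform integrability, the normalised edge counts converge to densities.

(a) The odd vertices of the limit $F$ have density at most $a^{0.4}$. Prune $F$ and then delete its remaining edges outside the core. By~\eqref{e:thetaR}, we delete edges of density $O(Ra^{0.4}+a)=O(\delta^6)$, and the odd vertices still have density $O(\delta^6)$. Next delete every kernel edge with an odd interior vertex. This concerns a proportion $O(\delta^3)$ of the kernel edges, and leaves a union of whole kernel edges whose odd vertices have density $O(\delta^6)$. Lemma~\ref{l:opt}(a) and~\eqref{e:density} give the claim.

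(b) Let $\Lambda$ be a large constant, and let $F\subseteq\Gamma$ maximise $|E(F)|-\Lambda\cdot\#\{\text{odd vertices}\}$. Then $F$ has at most $|E(\Gamma)|/\Lambda$ odd vertices. Adding a finite path modulo two never increases the objective, and this local property passes to the limit.

View $F^*$ from Lemma~\ref{l:opt}(b) as a subgraph of $\cT$, conditionally independent of $F$. At each vertex, pair up the edges of $F\triangle F^*$ at random. One edge is left over exactly at the odd vertices of $F$. Break each pair independently with probability $\zeta>0$. This splits $F\triangle F^*$ into finite paths $P$, and each end of $P$ comes from a broken pair or is odd in $F$. Therefore $|P\cap F^*|-|P\cap F|$ is at most $\Lambda$ times the number of ends of $P$ at broken pairs. By mass transport, the density of $F^*$ exceeds that of $F$ by at most $2\Lambda\zeta$ times the edge density of $\cT$. Letting $\zeta\to0$ and using~\eqref{e:density}, we see that $F$ has at least $(\alpha-o_\delta(1))\delta^2N$ edges.

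Finally, prune $F$. If $\Lambda$ is large, then this removes at most $\delta^3N$ edges and leaves at most $\rho N$ odd vertices. The surviving edges at vertices of $F$-degree at least four have density at most $\theta_R\int(\theta_Ry)^3\nu(dy)=O(\delta^4)$.
\end{proof}

\section{Bounding the circumference from above}\label{s:upper}
In this section $q=q_1$, $p=p_c(1+\eps)$, and an edge is open if it lies in $\omega_0\cup\omega_1$. Put $r=2\lceil1/\eps\rceil$. By Lemma~\ref{l:arm}, $A_p(r/2)\le C\eps$. Fix a large constant $K$. An edge is \emph{redundant} if it is the middle edge of an open path of length $2r+1$ and also lies on an open cycle of length at most $Kr$.

\begin{lemma}\label{l:red}
The expected number of redundant sprinkled edges is $o(N)$.
\end{lemma}
\begin{proof}
Given the open graph, each open edge is sprinkled independently with probability $O(\eta)$. So it suffices to show that there are $o(\eps^2n)$ redundant edges in expectation. Thinning $O(r)$ edges from $p$ to $p_0$ costs only a constant factor.

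Let $uv$ be redundant, with disjoint arms of length $r$ at $u$ and $v$. The short cycle contains a path other than $uv$ from a vertex $w$ of the first arm to a vertex $w'$ of the second, with interior disjoint from both arms.

Suppose that $w$ and $w'$ lie in the first halves of their arms. Then there are disjoint paths of length at most $Kr$ from $u$ to $w$, from $w$ to $w'$ and from $w'$ to $v$, and disjoint arms of length $r/2$ at $w$ and $w'$. The expected number of such edges is $O(n\,(D*\tau^{*3})(0)\,\eps^2)=o(\eps^2n)$.

Otherwise $u$ and $v$ are joined by an open path of length between $r/2$ and $(K+2)r$. After thinning, this path can be cut into three disjoint connections in at least $\binom{r/2}2$ ways. So the expected number of such edges is $O(n\,(D*\tau^{*3})(0)/r^2)=o(\eps^2n)$.
\end{proof}

\begin{lemma}\label{l:defect}
With probability at least $1-Ca^{0.1}-o(1)$, on every open cycle of length at least $\eps^2n$, all but at most $a^{0.4}N/2$ of the sprinkled edges are edges of $\Gamma$.
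\end{lemma}
\begin{proof}
Note that $\eps^2n/r\to\infty$. Let $e$ be a sprinkled edge of the cycle that is not an edge of $\Gamma$. For one of the two orientations of the cycle, $e=uv$ enters a block $B\ni v$ that either contains $u$ or is not nice. Let $e'$ be the next sprinkled edge, so that $e'$ starts in $B$. Let $P$ consist of the $r$ edges of the cycle before $e$, and $P'$ of the $r$ edges after $e'$. Apart from $O(1)$ choices of $e$, the paths $P$ and $P'$ are disjoint. By Lemma~\ref{l:red}, we may also ignore those $e$ for which $e$ or $e'$ is redundant.

Suppose first that $v$ has an arm of length $Kr/3$ in $\omega_0$. This arm avoids $P$, as $e$ is not redundant. By Lemma~\ref{l:arm} and the BK inequality, the expected number of sprinkled edges with two such disjoint arms is at most $nqd\cdot C\eps^2/K\le CN/K$.

Otherwise $B$ has diameter at most $2Kr/3$. Since neither $e$ nor $e'$ is redundant, both $P$ and $P'$ avoid $B$. In particular $u\notin B$, so $B$ is not nice. Condition on $B$ and apply the BK inequality outside it. By~\eqref{e:nice}, the expected number of such pairs $e,e'$ is at most
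\[
n\,\E\big[|B_0|;\,B_0\text{ is not nice}\big]\,(qd)^2A_p(r)^2\le C\sqrt a\,N .
\]
These counts do not depend on the cycle. Take $K=1/\sqrt a$ and apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:main}]
Consider an open cycle of length at least $\eps^2n$, and let $F$ consist of its edges that belong to $\Gamma$. Each block contains an even number of ends of sprinkled edges of the cycle. So, in the event of Lemma~\ref{l:defect}, $F$ has at most $a^{0.4}N$ odd vertices. By Proposition~\ref{p:even}(a), the cycle has at most $(\alpha+o_\delta(1))\delta^2N$ sprinkled edges. By Lemma~\ref{l:length}, its length is at most $(\alpha+o_\delta(1))\eps^2n$. This fails with probability at most $o_\delta(1)+o(1)$, and $\delta$ is arbitrary.
\end{proof}

\section{Lifting an even subgraph to paths}\label{s:paths}
We turn to the lower bound. Keep $q=q_1$, call the edges of $\Gamma$ \emph{red}, and reserve each nice block independently with probability $a$.

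\begin{proposition}\label{p:paths}
For every sufficiently large constant $\ell$, \whp\ $\omega_0\cup\omega_1$ contains $k$ vertex-disjoint paths with the following properties.
\begin{itemize}
\item Each path has exactly $\ell$ red edges and length $O(\ell M\chi)$. It meets only unreserved nice blocks of diameter at most $M\chi$.
\item $(\alpha-o_\delta(1))\delta^2N\le k\ell\le|E(\Gamma)|$.
\item Each path has two \emph{ends}, which are disjoint sets of at least $\delta\ell/2$ blocks, called \emph{ports}. A port meets no other path, and meets its own path in a single subpath. The ports of one end follow one of the first $\delta\ell$ red edges, and those of the other precede one of the last $\delta\ell$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $F$ from Proposition~\ref{p:even}(b) on the unreserved blocks, with $\rho$ very small in terms of $\delta$ and $\ell$. Fix a breadth-first spanning tree of each block. If a block has even $F$-degree, let its \emph{lining} be the unique subforest of this tree which, together with the edges of $F$, gives every vertex of the block even degree.

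Call a block \emph{exceptional} if it is odd in $F$, lies on a cycle of $\Gamma$ of length at most $\ell/\delta$, has diameter more than $M\chi$, or contains a vertex of degree at least four in the union of $F$ and the lining. By Lemma~\ref{l:counts}, \whp\ there are $o(N)$ blocks of the second and third kinds. Suppose that a block of the fourth kind lies on no cycle of length two. Then it has a vertex with four edge-disjoint paths in $\omega_0$, followed by sprinkled edges into four different nice blocks. The expected number of such vertices is at most $n(qd\chi/(a\chi))^4=o(N)$. So, if $\rho$ is small, then \whp\ at most $\delta^3N/\ell$ edges of $F$ meet exceptional blocks.

Take the linings of the non-exceptional blocks and the edges of $F$ between these blocks. This graph has maximum degree two. It has at most $2\delta^3N/\ell$ non-trivial path components, and each of its cycles has more than $\ell/\delta$ red edges. Cut it into vertex-disjoint paths with $\ell$ red edges each, which start and finish with red edges, skipping one red edge between consecutive paths. This loses at most $C\delta^3N$ red edges plus a proportion $C\delta$ of the rest. Each passage through a block has length at most $2M\chi$.

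As ports, use the blocks of $F$-degree two among the first and the last $\delta\ell$ passages of each path. In total at most $C\delta^4N$ passages go through blocks of larger $F$-degree. So discarding the paths with fewer than $\delta\ell/2$ ports at some end loses at most $C\delta^3N$ red edges.
\end{proof}

If a new edge arrives at a port, we can continue from it inside the port until we meet the path. Thus, if we enter a path through one end and leave through the other, we traverse at least $(1-2\delta)\ell$ of its red edges. Note also that
\begin{equation}\label{e:ports}
\text{any $\delta k$ ends contain at least $\delta^2k\ell/2\ge\delta^4N/2$ ports.}
\end{equation}

\section{Merging the paths into a cycle}\label{s:merge}
Add two further independent percolations: \emph{blue} edges with probability $q_2=\delta^2/(d\chi)$, and \emph{green} edges with probability $\eps^2/d$.

\begin{proposition}\label{p:merge}
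If $\ell$ is sufficiently large, then \whp\ the union of all four percolations contains a cycle with at least $(1-C\delta)k\ell$ red edges.
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:main}, assuming Proposition~\ref{p:merge}]
The last three rounds together form a single sprinkling with $b=1+\delta+\delta^2$. By Lemma~\ref{l:length} and Proposition~\ref{p:paths}, the cycle has length at least $(\alpha-o_\delta(1))\eps^2n$. The union of all rounds has parameter at most $p_c(1+(1+2\delta)\eps)$. Replace $\eps$ by $\eps/(1+2\delta)$ and let $\delta\to0$.
\end{proof}

By passing to a subsequence, we may assume that $\eps\le d^{-3}$ for all $d$ or that $\eps>d^{-3}$ for all $d$. The constants $c,c_0,c_1,\ldots$ and $C_0$ below do not depend on $\ell$, whereas $k=O(N/\ell)$.

\subsection{Merging by single edges when $\eps\le d^{-3}$}
\begin{lemma}\label{l:sampler}
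Suppose that $\eps\le d^{-3}$. For every $\xi>0$ there is $c>0$ such that \whp\ any two disjoint families of at least $\xi N$ nice blocks are joined by at least $cd\chi N$ edges of $Q^d$.
\end{lemma}
\begin{proof}
Let $\sigma>0$ be very small in terms of $a$ and $\xi$, and put $t=\sigma n/\chi^2$ and $y=\sigma a\xi N/4$. Choose two independent batches of uniformly random vertices, each of Poisson$(t)$ size. Given $\omega_0$, the blocks are hit independently. A nice block is hit by the first batch with probability at least $\sigma a/2$, and the same bound holds for being hit by the second batch only. So, if a pair $I,J$ violates the lemma, then \whp\ $y$ blocks of $I$ are hit by the first batch and $y$ blocks of $J$ by the second only. It therefore suffices to prove that the following holds \whp.
\begin{quote}
For every union $T$ of $y$ nice blocks from the first batch, all but at most $y/2$ of the new nice blocks from the second batch send at least $d\,(|T|/n)\,a\chi^2/2$ edges to $T$.
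\end{quote}
Indeed, $|T|\ge ya\chi^2$, so this gives $\Omega(d\chi N)$ edges between $I$ and $J$.

Reveal the blocks of the chosen vertices in order, with their free copies. These copies are independent and have uniform roots. Write $g=g_m$. By Lemma~\ref{l:kernel}(a), $g\le3\tau$ and $|g|^2=o(\chi)$. \textbf{Whp} each batch has at most $2t$ vertices, the first batch finds at most $3\sigma N/a$ nice blocks, and the revealed set $S$ always satisfies
\begin{equation}\label{e:state}
|S|\le5t\chi,\qquad\langle\one_S,D*g*\one_S\rangle=o(t\chi).
\end{equation}
The bound on the number of nice blocks and the bound on $|S|$ follow from Chebyshev's inequality,~\eqref{e:nice} and~\eqref{e:tg}. The last bound follows from Markov's inequality, since for $4t$ free copies the expectation is at most $(4t\chi)^2|g|/n+4t\chi(\tau*\tau*D*g)(0)=o(t\chi)$. We stop the process if~\eqref{e:state} fails.

Fix $T$ after the first batch, and put $f=D*\one_T$ and $u=|T|/n$. Then $|T|$ has order $t\chi$ and $u$ has order $1/\chi$. Consider a step of the second batch, with new block $B$ and free copy $\widehat\cC$. Let $X=\sum_{x\in B}f(x)$ and $\widehat X=\sum_{x\in\widehat\cC}f(x)$, so that $B$ sends $dX$ edges to $T$. By Lemma~\ref{l:kernel}(a),
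\[
\|\tau*f\|_2\le|g|\sqrt{un}+(1+o(1))\chi u\sqrt n=(1+o(1))\chi u\sqrt n .
\]
As the root is uniform, $\E[\widehat X|\widehat\cC|]=u\,\E|\widehat\cC|^2$. So~\eqref{e:tg} and Lemma~\ref{l:second} give
\[
\E\big(\widehat X-u|\widehat\cC|\big)^2=\E\widehat X^2-u^2\,\E|\widehat\cC|^2\le\frac\chi n\|\tau*f\|_2^2-(1-o(1))u^2\chi^3=o(u^2\chi^3).
\]
By~\eqref{e:loss}, Lemma~\ref{l:kernel}(a) and~\eqref{e:state},
\[
\E(\widehat X-X)\le\frac\chi n\langle\one_S,\tau*f\rangle\le\frac\chi n\Big(o(|T|)+\frac{2\chi|S||T|}n\Big)\le(10\sigma+o(1))\chi u .
\]
If $B$ is nice and $X<ua\chi^2/2$, then one of $u|\widehat\cC|-\widehat X$ and $\widehat X-X$ exceeds $ua\chi^2/4$. Whatever the past, this has probability at most $50\sigma/(a\chi)$. The probability that it happens in $y/2$ of the at most $2t$ steps is at most $(C\sigma/(a^2\xi))^{\sigma a\xi N/8}$. For small $\sigma$, this beats the union bound over the at most $2^{3\sigma N/a}$ choices of $T$.
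\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:merge} for $\eps\le d^{-3}$]
Call one end of each path its entry and the other its exit. Draw an arc from $P$ to $P'$ if a blue edge joins a port in the exit of $P$ to a port in the entry of $P'$. By~\eqref{e:ports} and Lemma~\ref{l:sampler}, the probability that there is no arc from one given set of $\delta k$ paths to another, disjoint one is at most $(1-q_2)^{cd\chi N}\le\e^{-c\delta^2N}$. For large $\ell$ this beats the union bound over $4^k$ pairs of sets. Lemma~\ref{l:dfs} gives a directed cycle through $(1-5\delta)k$ paths, which lifts to the required cycle.
\end{proof}

\subsection{Growing long chains when $\eps>d^{-3}$}
Lemma~\ref{l:sampler} can fail in this range, because a block may see only a small part of the cube. We instead combine a lower bound on the number of connections inside large families with the sparsity of small families, an approach that goes back to Krivelevich~\cite{K19}.

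Put $t_0=\lceil100\log(1/\eps)\rceil=o(\chi)$. A \emph{link} is a reserved block of diameter at most $M\chi$ that sends exactly two blue edges to ports, where the two ports belong to different paths and the two edges leave from vertices at $\omega_0$-distance at least $t_0$.\begin{lemma}\label{l:links}
There is $c>0$ such that \whp\ every set of at least $\delta k$ ends spans at least $cN$ links.
\end{lemma}
\begin{proof}
For a nice block $B$ and a family $\mathcal A$ of nice blocks, let $w(B,\mathcal A)$ be $q_2$ times the number of edges of $Q^d$ from $B$ to other blocks of $\mathcal A$. Apply Proposition~\ref{p:local} to an auxiliary sprinkling with probability $Kq_2$, where $K$ is a large constant. Given $\omega_0$, the degree of $B$ into $\mathcal A$ is binomial with mean $Kw(B,\mathcal A)$. In the limit, a block of type $x$ has a Poisson$(K\delta^2x|\nu|)$ number of neighbours, each reserved with probability $a$.

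Let $K\to\infty$ and compare these two descriptions using Chebyshev's inequality. We find that \whp\ all but $o(N)$ nice blocks have total weight at most $C_0=2\delta^2|\nu|/a$. Let $\cR$ be the family of reserved blocks with this property. Deleting $o(N)$ vertices does not affect the local limit. So the same comparison shows that \whp\ all but $o(N)$ nice blocks $B$ have $w(B,\cR)\ge c_0=\delta^2a^2|\nu|/2$.

Condition on all of this and on the paths, none of which depends on the blue edges. Let $\mathcal A$ be the family of ports in a given set of at least $\delta k$ ends. By~\eqref{e:ports}, $\sum_{B\in\cR}w(B,\mathcal A)\ge c_0\delta^4N/4$. The sum has $O(N)$ terms, each at most $C_0$, so at least $c_1N$ terms are at least $c_1$, for some $c_1>0$. Each corresponding block, independently and with probability at least $c_1^2\e^{-2C_0}/3$, sends exactly two blue edges to ports, both into $\mathcal A$. So at least $c_2N$ blocks do this, except with probability $\e^{-c_2N}$. For large $\ell$ we can take a union bound over the $4^k$ sets of ends.

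It remains to see that only $o(N)$ blocks with two such edges fail to be links. Lemma~\ref{l:counts}(c) handles the diameter. If both ports lie on one path, then the block lies on a red and blue cycle of length at most $\ell+2$, and Lemma~\ref{l:counts}(a) applies. Finally, suppose that the two edges lead to different blocks and leave from vertices at distance less than $t_0$. The expected number of such configurations is at most $n|g_{t_0}|(q_2d)^2(a\chi)^{-2}=o(N)$.
\end{proof}

A \emph{knot} of size $v$ is a set of $v$ paths that is connected by links and spans at least $2v$ links. Put $v_1=\lfloor\e^{0.4d}\rfloor$.

\begin{lemma}\label{l:knots}
\textbf{Whp} there is no knot with size in $[d,v_1]$, and every family of disjoint knots of size less than $d$ covers $o(N)$ paths.
\end{lemma}
\begin{proof}
Let $v\le v_1$. In a knot of size $v$, choose $v-1$ links forming a spanning tree and $v$ further links. Realise them by geodesics inside the links and ports. Together with the paths, this gives an open subgraph with $O(\ell M\chi v)$ edges. In each of the $v$ further links, choose a subpath of length $t_0$, and let $X$ be the set of the $2v$ endpoints of these subpaths. Then $X$ is connected in the rest of the subgraph. The subgraph survives thinning to $p_0$ with probability $\e^{-O(\ell Mv)}=\eps^{o(v)}$.

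We bound the expected number of such sets $X$ at $p_0$. By~\eqref{e:tg}, the expected number of $2v$-sets lying in one component is at most $n\,\E|B_0|^{2v-1}/(2v)!\le N(4\chi^4)^v$. Since $(p_0d)^{t_0}\le2$, Lemma~\ref{l:kernel}(b) shows that every $2v$-set $X$ has
\[
(p_0d)^{t_0}\langle\one_X,D^{*t_0}*\one_X\rangle\le2v\cdot3\eps^{10}.
\]
So the probability that $X$ is perfectly matched by disjoint open paths of length $t_0$ is at most $(3v\eps^{10})^v/v!\le(9\eps^{10})^v$. As $\chi\le1/\eps$, the BK inequality gives at most $N(36\eps^6)^v$ sets in expectation.

Disjoint knots give different sets $X$. Hence the largest number $Z_v$ of disjoint knots of size $v$ has $\E Z_v\le N\eps^{5v}$. Thus $\sum_{d\le v\le v_1}\E Z_v=o(1)$ and $\sum_{v<d}v\,\E Z_v=o(N)$.
\end{proof}

A \emph{chain} is a sequence of $\lceil v_1/2\rceil$ distinct paths joined consecutively by links, in which each path is entered through one end and left through the other.

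\begin{lemma}\label{l:chains}
\textbf{Whp} there are disjoint chains covering at least $(1-2\delta)k$ paths.
\end{lemma}
\begin{proof}
Assume the conclusions of Lemmas~\ref{l:links} and~\ref{l:knots}. We claim that every family of at least $\delta k$ paths contains a chain or a knot of size less than $d$. The lemma follows by removing these one at a time.

Repeatedly discard a path that has an end with fewer than eight links to the remaining paths. If all paths were discarded, then the offending ends would span fewer than $8k$ links, which contradicts Lemma~\ref{l:links} for large $\ell$. So we obtain a nonempty family in which every end has at least eight links.

Run a depth-first search in this family. When a path is first reached through one end, we explore only the links at its other end, and we pop the path once they all lead to visited paths. The visited paths are connected by links, and they span at least four links for each popped path. Stop when the stack is empty or $v_1$ paths have been visited. If at least half of the visited paths have been popped, then the visited paths form a knot, whose size must be less than $d$. Otherwise the stack contains a chain.
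\end{proof}

\subsection{Stitching the chains into a cycle}
The chains will be joined by short green paths, which must avoid the chains themselves. Fix a large constant $t$. A vertex is \emph{crowded} if $h=\lceil d/(15t)\rceil$ of its neighbours are the middle vertices of edge-disjoint paths of length $2t$ that are open in the first three rounds. By Lemma~\ref{l:arm} and the BK inequality, this has probability at most $(Cd/t^2)^h/h!\le2^{-h}$. So \whp\ at most $n2^{-h/2}$ vertices are crowded.

\begin{proof}[Proof of Proposition~\ref{p:merge} for $\eps>d^{-3}$]
Condition on the first three rounds. The chains from Lemma~\ref{l:chains} give $j\le\e^{0.3d}$ vertex-disjoint open paths, each with at least $(1-2\delta)\ell v_1/2$ red edges. Remove $t$ vertices from both extremities of each of them, and let $U$ be the vertex set of what remains. A vertex with at least $d/5$ neighbours in $U$ is crowded, as we see by selecting every $(2t+1)$-st such neighbour along the paths.

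The \emph{entry} and \emph{exit} of a chain are its initial and final subpaths with $\delta\ell v_1/2$ red edges each. Put $\rho=\lceil d^{0.6}\rceil$. A \emph{connector} is a path of $Q^d$ of length at most $3\rho+2$, with both endpoints in $U$ and its interior outside $U$. Let $I,J$ be disjoint families of at least $\delta j$ chains. Let $A$ be the union of the exits in $I$, and $B$ the union of the entries in $J$. Then $|A|,|B|=\Omega(N)\ge nd^{-10}$.

We claim that there are at least $n\exp(-d^{0.7})$ disjoint connectors from $A$ to $B$. Suppose that a maximal disjoint family is smaller, and let $Z$ consist of its vertices and the crowded vertices. At most $|Z|(d+1)^{\rho+2}=o(|A|)$ vertices are within distance $\rho+2$ of $Z$. By concentration of measure on the cube~\cite{H}, any two sets of density at least $d^{-11}$ are at distance $O(\sqrt{d\log d})$. So there is a path $x_0\dots x_s$ from $A$ to $B$ with $s\le\rho$, all of whose vertices are at distance more than two from $Z$.

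We reroute this path around $U$. Let $e_1,\dots,e_d$ be the unit vectors, and start by stepping from $x_0$ to some $x_0+e_i\notin U$. Suppose that we have reached $x_l+e_i\notin U$ with $l<s$. None of $x_l+e_i$, $x_l$ and $x_{l+1}$ is crowded, so there is $i'$ such that
\[
x_l+e_i+e_{i'},\qquad x_l+e_{i'},\qquad x_{l+1}+e_{i'}
\]
all lie outside $U$. Walk through these three vertices in order. On reaching a neighbour of $x_s$ in this way with $l+1=s$, step to $x_s$. The walk contains a connector from $A$ to $B$ that avoids $Z$. This contradicts maximality and proves the claim.

Each connector is entirely green with probability at least $d^{-7(3\rho+2)}\ge\exp(-d^{0.7})$. By Chernoff's bound and a union bound over $4^j$ pairs, \whp\ every pair $I,J$ has at least $\e^{0.69d}$ disjoint green connectors from $A$ to $B$.

Take a maximal family of disjoint green connectors from exits to entries, with at most one for each ordered pair of distinct chains. It covers at most $j^2(3\rho+3)<\e^{0.69d}$ vertices. Hence, for every $I,J$ as above, some green connector from $I$ to $J$ avoids it. By maximality, the family already contains a connector for that pair of chains. Lemma~\ref{l:dfs} now gives a cycle through $(1-5\delta)j$ chains, which omits from each of them only parts of its entry and exit. This cycle has at least $(1-C\delta)k\ell$ red edges.
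\end{proof}

\end{document}
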